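\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\title[Non-Uniqueness of the Plane Jet]{Non-Uniqueness of the Homothetic Plane Jet for the Incompressible Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
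\begin{document}
\begin{abstract}
The Gaussian plane jet is an explicit homothetic self-similar solution of the unforced three-dimensional Navier-Stokes equations. We prove that at every sufficiently large Reynolds number it is not determined by its initial data. There are uncountably many other global solutions, smooth for positive time, whose difference from the jet lies in the Leray energy class, satisfies the energy equality, and tends to zero in $L^2$ at the initial time. At small Reynolds number the jet is unique in the class of solutions we construct, and at no Reynolds number does it have an unstable eigenvalue in $L^2$. The new solutions consist of infinitely many generations of exponentially small instability waves, each seeded by the Reynolds stress of shorter ones. The proof is not computer assisted.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the Cauchy problem on $\R^3$, with coordinates $(x,y,z)$, for
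\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
One of its simplest solutions is the plane jet
\[
\bar u_\beta=U(t,y)e_1,\qquad U=\beta t^{-1/2}P(y/\sqrt t),\qquad P(\xi)=e^{-\xi^2/4},
\]
where $\beta>0$ is the Reynolds number. Its data $u_0=2\sqrt\pi\beta\,\delta_0(y)e_1$ is $(-1)$-homogeneous and lies in the Koch-Tataru space $BMO^{-1}$ \cite{KT}. The jet is one of the shear flows of Okamoto \cite{O}. It is \emph{homothetic} in the sense of Binz and Coiculescu \cite{BC}: all of its multiples are self-similar solutions.

Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from an unstable eigenvalue of a self-similar solution. Albritton, Bru\'e, and Colombo \cite{ABC} did so with a force, by multiplying an unstable Euler flow by a large constant. Binz and Coiculescu observed that without a force this singular limit needs a homothetic profile, and proved that in three dimensions no nontrivial one has regular data. They left open the uniqueness question for the explicit examples with singular data, the jet among them.

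Non-uniqueness of unforced Leray-Hopf solutions is now known. Hou, Wang, and Yang \cite{HWY} and Cadiot, Ionescu, Jia, and Palasek \cite{CIJP} constructed unstable self-similar solutions with computer assistance. Buckmaster, Coiculescu, and Li used a discretely self-similar vortex ring (see the account in \cite{G}). Hou, Qin, Song, and Zhang \cite{HQSZ} gave an analytic proof using an infinite array of swirls. In all of these works the data is built for the purpose. For prescribed smooth data, Cheskidov, Dai, and Palasek \cite{CDP}, following \cite{CP}, constructed additional solutions that are smooth for $t>0$. Their energy enters from infinite wave number, and they are not in the energy class.

We prove non-uniqueness for the jet itself, with a perturbation that starts with no energy and draws all of it from the jet. To our knowledge this is the first such result for a classical exact solution.

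\begin{theorem}\label{MAIN}
There are $\beta_0,c>0$ with the following property. For every $\beta\ge\beta_0$ there are $\gamma>0$ and a nonzero
$w\in C([0,\infty);L^2(\R^3))\cap C^\infty((0,\infty)\times\R^3)$
such that $\bar u_\beta+w$ is a mild solution of Equation \eqref{NS} with $u_0=2\sqrt\pi\beta\,\delta_0(y)e_1$, and for all $t>0$
\begin{gather}
\sqrt t\,\|w(t)\|_{L^\infty}+t^{-\gamma/2}\big(\|w(t)\|_{L^2}+\sqrt t\,\|\nabla w(t)\|_{L^2}\big)\le e^{-c\beta},\label{BOUND}\\
\frac12\|w(t)\|_{L^2}^2+\int_0^t\|\nabla w\|_{L^2}^2=-\int_0^t\!\!\int_{\R^3}\partial_yU\,w_1w_2 .\label{ENERGY}
\end{gather}
The translates of $w$ in $x$ and $z$ give uncountably many such solutions.
\end{theorem}

The phenomenon requires a large Reynolds number, and it is invisible to the spectral approach of \cite{JS}.

\begin{proposition}\label{UNIQ}
\begin{enumerate}
\item There is $c_0>0$ such that, if $\beta\le c_0$, every mild solution $\bar u_\beta+w$ with the same data, $w\in L^\infty(0,T;L^2)$, and $\sqrt t\|w(t)\|_{L^\infty}\le c_0$ has $w=0$.
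\item For every $\beta$, the equations linearized around $\bar u_\beta$ have no nonzero solution in $C([0,T];L^2)\cap L^2_{\rm loc}((0,T];H^1)$ with zero data. In particular, in self-similar variables they have no $L^2$ eigenfunction whose eigenvalue has real part greater than $-1/4$.
\end{enumerate}
\end{proposition}

The mechanism is as follows. A disturbance with horizontal wave number $k$ has rescaled wave number $|k|\sqrt t$. It therefore drifts through the band in which the jet is unstable for the Euler equations, gains a finite factor $M$ that is exponential in $\beta$, and decays. The Reynolds stress of a modulated wave train seeds much longer waves, which gain the same factor later. Waves of size roughly $1/M$ can thus sustain one another through infinitely many generations, accumulating at $t=0$.

The recycling of transient growth by the nonlinearity is a known heuristic \cite{BDT}, as is the arrival of errors from infinitely small scales \cite{Lo}. Choosing short waves so that their stress creates a given long wave is an idea from convex integration, used for smooth solutions in \cite{CP,CDP}. The closest work is \cite{HQSZ}, where transient growth and the sign of a time-integrated stress carry a perturbation from one swirl to the next. There the gaps between scales are built into the data. The jet has no gaps: it amplifies every scale, and unwanted intermediate scales are fed more strongly than the intended ones.

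The proof has three main steps. Lemma \ref{LONG} shows that very long waves do excite the unstable mode. Lemma \ref{SIGN} shows that the feedback has a sign. Section \ref{sec:cascade} builds a cascade that keeps its own spectral gaps while it concentrates on a Cantor set as $t\to0$. This concentration is needed because waves filling a whole line segment would have energy bounded away from zero.

The jet has infinite energy, so it is the difference of the two solutions that lies in the Leray class. Our exponent $\gamma$ is very small, and we do not construct a second self-similar profile. Uniqueness for the data $\mathrm{P.V.}(\beta/y)e_1$ and $\beta(y^2+z^2)^{-1/2}e_1$, also considered in \cite{BC}, remains open.

Throughout, $C$ and $c$ are absolute positive constants, except that $c$ in $e^{\pm c\beta}$ may depend on a small constant $\epsilon$ fixed in Section \ref{sec:cascade}. The letter $L$ denotes a factor of size $e^{o(\beta)}$ as $\beta\to\infty$, which may depend on $\epsilon$ and change from line to line. It absorbs powers of $\beta$, and any quantity bounded by $C_\delta\beta^{C_\delta}e^{C\delta\beta}$ for every $\delta>0$.

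\section{The Linearized Equations}
\subsection{Self-Similar Variables}
The perturbation must solve
\begin{equation}\label{PERT}
\partial_tw-\Delta w+U\partial_xw+w_2\,\partial_yU\,e_1+\nabla p=w\times\curl w,\qquad\dv w=0 .
\end{equation}
We look for $w$ invariant under the reflections in $y$ and in $z$. Take the Fourier transform in $(x,z)$, with frequency $k=(k_x,k_z)=|k|(\cos\theta,\sin\theta)$. Since $w$ is real, we may assume $k_x\ge0$ and extend all definitions by complex conjugation. Put $e_\parallel=(\cos\theta,0,\sin\theta)$, $e_\perp=(-\sin\theta,0,\cos\theta)$, and
\[
\xi=y/\sqrt t,\quad\tau=\log t,\quad\alpha=|k|\sqrt t,\quad b=\beta\cos\theta,\quad\kappa=b\alpha,\quad r=k_z/k_x .
\]
For fixed $k$ we also use $\alpha$ as the time variable. Dots denote $\partial_\tau$. Write
\[
\hat w=t^{-1/2}v,\qquad v=\psi'e_\parallel-i\alpha\psi\,e_2+s\,e_\perp,\qquad\omega=\psi''-\alpha^2\psi,
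\]
where $\psi,\omega$ are odd in $\xi$ and $s$ is even. If the right side of \eqref{PERT} has transform $t^{-3/2}g$, then with $\cL=\partial_\xi^2+\frac\xi2\partial_\xi+1$,
\begin{equation}\label{OS}
\begin{aligned}
\dot\omega&=(\cL-\alpha^2)\omega-i\kappa T_\alpha\omega+g_\parallel'-i\alpha g_2,\qquad T_\alpha\omega:=P\omega-P''\psi,\\
\dot s&=(\cL-\tfrac12-\alpha^2)s-i\kappa Ps-i\alpha\beta\sin\theta\,P'\psi+g_\perp .
\end{aligned}
\end{equation}
Let $X$ be the odd functions in $L^2(P^{-1}d\xi)$. On $X$ the operator $\cL$ is self-adjoint, with eigenvalues $0,-1,-2,\dots$ and kernel spanned by $P'$. Our unknown is $Z=(\omega,s')\in X^2$, which up to signs is the rescaled horizontal vorticity. We also use the weaker norm
\[
\|\omega\|_A^2=\int A|\omega|^2,\qquad A=\frac{e^\varrho-1}{\varrho}=\int_0^1e^{\sigma\varrho}d\sigma,\qquad\varrho=\frac{\xi^2}4-\frac12 .
\]
Note that $P''=\varrho P$ and $AP''=P_*-P$, where $P_*=P(\sqrt2)$.

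For $\xi>0$ we have
$\psi(\xi)=-\frac12\int_0^\infty\int_{|\xi-\eta|}^{\xi+\eta}e^{-\alpha\sigma}d\sigma\,\omega(\eta)\,d\eta$,
which also defines $\psi$ when $\alpha=0$. It follows that
\begin{equation}\label{BS}
\|\psi\|_{L^\infty}+\|(\psi',\alpha\psi)\|_{L^2\cap L^\infty}\le C\|\omega\|_A,\qquad
\|(T_\alpha-T_0)\omega\|_X\le C\alpha\|\omega\|_A .
\end{equation}
Apart from $\cL-\alpha^2$, the operator acting on $Z$ in \eqref{OS} therefore has norm at most $C\beta\alpha$.

Let $\cU(\alpha,\ta)$ be the propagator of \eqref{OS} with $g=0$ and with the scalar term $-\alpha^2$ deleted. In this section, solutions are orbits of $\cU$. We have $\|\cU(\alpha,\ta)\|\le e^{C\beta(\alpha-\ta)}$. Since $\alpha\,d\tau$ is integrable near $\tau=-\infty$, there is a unique solution $\Phi(\alpha)$ with
\[
\Phi(0)=\big(\xi P/(4\sqrt\pi),\,0\big).
\]
It describes a slow modulation of the strength of the jet.

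Conjugating $\cL$ to a harmonic oscillator gives, for a positive weight $m$ and $f=(m/P)^{1/2}h$,
\begin{equation}\label{WEIGHT}
-\re\int\frac mP\,\bar h\,\cL h=\int|f'|^2+\Big(\frac{\xi^2}{16}-\frac34-\Big(\frac{m'}{2m}\Big)^2\Big)|f|^2 .
\end{equation}
The lowest eigenvalue of $-\partial_\xi^2+\xi^2/16$ is $1/4$ on even functions and $3/4$ on odd functions.

\subsection{Instability}
Consider Arnold's form $H_\alpha(\omega,\tilde\omega)=\int(A\omega+\psi)\overline{\tilde\omega}$ on the odd functions in $L^2(A\,d\xi)$; see \cite{GS} for its use in a viscous problem. Since $(T_\alpha-P_*)\omega=-P''(A\omega+\psi)$, the operator $T_\alpha$ is symmetric for $H_\alpha$. The weight $m=AP=P_*\int_0^1e^{-\sigma\varrho}d\sigma$ satisfies $|m'/2m|\le\frac35\cdot\frac{|\xi|}4$. So \eqref{BS} and \eqref{WEIGHT} give, along any solution,
\begin{equation}\label{HDOT}
\frac d{d\tau}H_\alpha(\omega)\le-c\|\omega\|_1^2+C\|\omega\|_A^2,\qquad
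\|\omega\|_1^2:=\int|(\sqrt A\,\omega)'|^2+\xi^2A|\omega|^2 .
\end{equation}
The next lemma is of a classical type, compare \cite{Lin}.

\begin{lemma}\label{RAY}
There is $\alpha_0$, with $\alpha_0^2>9/32$, such that $H_\alpha$ is coercive for $\alpha>\alpha_0$. For $0<\alpha<\alpha_0$, the operator $T_\alpha$ has simple eigenvalues $c_+$ and $c_-=\bar c_+$ with $\im c_+>0$. Its eigenvectors $\omega_\pm$ satisfy $H_\alpha(\omega_\pm)=0\ne H_\alpha(\omega_+,\omega_-)$, and $H_\alpha$ is coercive on their $H_\alpha$-orthogonal complement.
\end{lemma}
\begin{proof}
The form $H_\alpha$ is a compact perturbation of $\|\cdot\|_A^2$. By the Birman-Schwinger principle, its negative and null directions correspond to the eigenvalues of $-\partial_\xi^2-1/A$, on odd functions, that are below or equal to $-\alpha^2$. This operator annihilates $P-P_*$, so it is nonnegative on odd functions vanishing at $\sqrt2$. Hence it has at most one negative eigenvalue $-\alpha_0^2$. With $\nu=\sqrt2\alpha$,
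\[
\frac{H_\alpha(P')}{\|P\|_{L^2}^2}=\frac14\int_0^1\frac{e^{-\sigma/2}\,d\sigma}{(1-\sigma/2)^{3/2}}-\big(1-\sqrt\pi\,\nu e^{\nu^2}\operatorname{erfc}\nu\big).
\]
The integrand is convex, so the trapezoid rule bounds the first term by $(1+2\cdot1.2+1.72)/16=0.32$. At $\nu=3/4$ we have $e^{\nu^2}\operatorname{erfc}\nu<0.508$, so the bracket exceeds $0.324$. Thus the eigenvalue exists and $\alpha_0^2>9/32$.

Let $\alpha<\alpha_0$. Pontryagin's theorem \cite[Ch.~IX]{Bog} says that a bounded self-adjoint operator on a Pontryagin space with one negative square has a nonpositive eigenvector. Suppose its eigenvalue $c_+$ were real. It is not $P_*$, because $H_\alpha$ is nondegenerate. Then $(P-c_+)\omega=P''\psi$ and $\omega\in L^2$ force $\psi$ to vanish at any positive root of $P=c_+$. Integrating by parts on each side of that root gives
$\int_0^\infty|\psi'-P'\psi/(P-c_+)|^2+\alpha^2|\psi|^2=0$,
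a contradiction. So there is a conjugate pair of nonreal eigenvalues, and their eigenvectors are null. A form with one negative square has no null plane, so $H_\alpha(\omega_+,\omega_-)\neq0$ and the complement is positive. On the complement $T_\alpha$ has real spectrum, so $c_\pm$ are simple.
\end{proof}

Choose $\omega_\pm$ smooth in $\alpha$. Write $\omega=p_+\omega_++p_-\omega_-+\omega_0$ with $\omega_0$ in the complement, and set
\[
p_0^2=|p_-|^2+H_\alpha(\omega_0)=H_\alpha(\omega)+|p_-|^2-2\re\big(p_+\bar p_-H_\alpha(\omega_+,\omega_-)\big).
\]
The $p_\pm$ are integrals of $\omega$ against smooth, exponentially decaying functions, onto which $\cL$ can be moved. On a compact subinterval of $(0,\alpha_0)$ we therefore have $|p_+|+p_0\approx\|\omega\|_A$ and, by \eqref{HDOT},
\begin{equation}\label{MODES}
\dot p_\pm=-i\kappa c_\pm p_\pm+O(\|\omega\|_A),\qquad\tfrac d{d\tau}p_0^2\le O(\|\omega\|_A^2),
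\end{equation}
uniformly in $b$. For large $b$ the \emph{unstable cone} $|p_+|\ge p_0$ is thus forward invariant on that interval. Inside it, $\frac d{d\tau}\log|p_+|=\kappa\im c_++O(1)$. Outside it, $p_0$ grows at rate $O(1)$. Define
\[
G(\alpha)=2\int_0^{\min(\alpha,\alpha_0)}\im c_+,\qquad M=e^{\beta G(\alpha_0)} .
\]
The function $G$ is Lipschitz, and strictly increasing on $[0,\alpha_0]$.

\subsection{Long Waves}
For $\alpha\sim1/b$, Equation \eqref{OS} reduces to the linearized Prandtl equation. The growth found in the next proof is of the kind discovered by G\'erard-Varet and Dormy \cite{GD}. The point is that the particular solution $\Phi$ undergoes it.

\begin{lemma}\label{LONG}
For every small $\delta>0$ and all $b\ge b_0(\delta)$, the first component of $\Phi(\delta)$ lies in the unstable cone and has $|p_+|\ge c_\delta$.
\end{lemma}
\begin{proof}
\emph{Step 1.} By \eqref{BS}, as $b\to\infty$ with $\kappa$ fixed, the first component of $\Phi$ converges in $X$ to the solution of $\dot\omega=\cL\omega-i\kappa T_0\omega$. For this limit, $V=\int_\xi^\infty\omega$ solves
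\[
\dot V=(\cL-\tfrac12)V-i\kappa\Big(PV+|P'|\int_0^\xi V\Big),\qquad\xi>0 .
\]
The Duhamel series shows that $\Theta(\kappa)=\int_0^\infty V$ is entire of exponential type, and that $V>0$ when $\kappa=i\mu$ with $\mu>0$. For such $\kappa$ and even $h$,
\[
\frac d{d\tau}\int_0^\infty hV=\int_0^\infty\Big(\dot h+h''-\frac\xi2h'+\mu Ph+\mu\int_\xi^\infty h|P'|\Big)V .
\]
For $h=(\nu-P)^{-2}$ with $\nu>1$, the bracket is at most $(C_\nu+\nu\mu)h$. Hence $\limsup_{\mu\to\infty}\mu^{-1}\log\Theta(i\mu)\le2$. For $h=P^n$ with $n=\frac65\sqrt\mu$, the bracket equals
\[
\Big((n^2+n-\dot n)\frac{\xi^2}4-\frac n2+\mu\frac{n+2}{n+1}P\Big)h\ \ge\ \Big(\mu+\frac{\sqrt\mu}5\Big)h
\]
for large $\mu$, since $P\ge1-\xi^2/4$. Hence $\Theta(i\mu)\ge ce^{2\mu+4\sqrt\mu/5}$.

A function of exponential type in the upper half-plane that is bounded on $\R$ and has type at most zero on the imaginary axis is bounded \cite[Theorem 6.2.4]{Boas}. Applied to $e^{2i\kappa}\Theta(\kappa)/(\kappa+i)$, this shows that $\Theta(\kappa)$ is not $O(\kappa)$ as $\kappa\to+\infty$. Here we used $\Theta(-\kappa)=\overline{\Theta(\kappa)}$ on $\R$.

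\emph{Step 2.} We modify $H_\alpha$ so that it decreases. Let $\mathcal J\omega=P'\omega+P''\int_\xi^\infty\omega$ on $\xi>0$; this is the good unknown of \cite{MW}. One checks that $\mathcal JT_0=P\mathcal J$. If $\mathcal J\omega=0$, then $\omega$ is a multiple of $P''$ on $\xi>0$, so $\omega=0$ whenever $\|\omega\|_1<\infty$. By compactness and \eqref{HDOT}, there are finitely many $\phi_j\in C_c^\infty(0,\infty)$ with
\[
\tfrac d{d\tau}H_\alpha(\omega)\le-3\|\omega\|_A^2+\sum|\langle\mathcal J\omega,\phi_j\rangle|^2 .
\]
Set $B(\omega)=\sum_j\int_0^{\sigma_0}(1-\sigma/\sigma_0)|\langle e^{-i\sigma P}\mathcal J\omega,\phi_j\rangle|^2d\sigma$. Its derivative in the direction $-iT_0\omega$ is
\[
-\sum|\langle\mathcal J\omega,\phi_j\rangle|^2+\frac1{\sigma_0}\sum\int_0^{\sigma_0}|\langle e^{-i\sigma P}\mathcal J\omega,\phi_j\rangle|^2d\sigma .
\]
By Plancherel's theorem in the variable $P$, the last term is at most $\|\omega\|_A^2$ for a large fixed $\sigma_0$. The derivative of $B$ in the direction $\cL\omega$ is $O(\|\omega\|_A^2)$, since $B$ only involves smooth test functions. So $\tilde H=H_\alpha+B/\kappa$ satisfies
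\[
\tfrac d{d\tau}\tilde H\le(-2+C\alpha+C/\kappa)\|\omega\|_A^2\le-\|\omega\|_A^2
\]
for $\kappa\ge\kappa_1$ and $\alpha\le\alpha_1$, including in the limit equation.

If $\tilde H\ge0$ for all $\kappa\geq\kappa_1$ in the limit equation, then $\int^\infty\|\omega\|_A^2d\tau<\infty$. Since $|\dot\Theta|\le C\kappa\|\omega\|_A$, this gives $\Theta=O(\kappa)$, contradicting Step 1. So $\tilde H<0$ at some $\kappa_2\ge\kappa_1$. For large $b$ we conclude that $\tilde H(\Phi)\le-c$ when $\kappa_2/b\le\alpha\le\alpha_1$.

\emph{Step 3.} Let $\delta'<\delta\le\alpha_1$, and suppose that $\Phi$ stays outside the cone on $[\delta',\delta]$. Then $\tilde H<0$ gives $p_0^2\le|p_-|^2+O(p_0|p_-|+p_0^2/\kappa)$, so $\|\omega\|_A=O(|p_-|)$. By \eqref{MODES},
\[
\|\omega(\delta)\|_A\le C_{\delta'}\exp\big(Cb\delta'-bG(\delta)+bG(\delta')\big).
\]
For small $\delta'$ this tends to zero as $b\to\infty$, contradicting $\tilde H\le-c$. Hence $\Phi$ enters the cone and stays there, and $\tilde H\le-c$ gives the lower bound.
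\end{proof}

In particular, for $b\ge\beta/2$ and large $\beta$,
\begin{equation}\label{LOWER}
|p_+(\Phi(\alpha))|\ge c_\delta\,e^{b(G(\alpha)-G(\delta))},\qquad\delta\le\alpha\le\alpha_0-\delta .
\end{equation}

\subsection{The Duhamel Kernel}
Tildes refer to an earlier time $\tilde t<t$. The Duhamel kernel of \eqref{OS}, acting on $g\in L^2(P^{-1}d\xi)$, is
\[
K=e^{\ta^2-\alpha^2}\cU(\alpha,\ta)D,\qquad Dg=(g_\parallel'-i\ta g_2,\ g_\perp').
\]
Let $\Gamma=(1+(\tau-\tilde\tau)^{-1/2})e^{-c(\alpha^2-\ta^2)}$. We write $h=\cO(B)$ if, at fixed times, $|k|^{|j|}\|\partial_k^jh\|\le LB$ for every multi-index $j$, with $L$ depending on $j$.

Fix three smooth cutoffs with values in $[0,1]$. The function $\chi_-(\alpha)$ equals one near zero and vanishes for $\alpha\ge2^{-10}$. The function $\chi_+(\alpha)$ vanishes for $\alpha^2\le9/32$ and equals one near $[\alpha_0,\infty)$. The function $\vartheta(r)$ is a fixed even bump dilated by $\epsilon$, equal to one near zero and supported in $|r|\le\epsilon$. Finally, put
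\[
F=2P+\xi\int_0^\xi P,\qquad F_1=\int_0^\xi F,\qquad\text{so that}\quad F''=P,\quad F_1-\tfrac\xi2F=F'.
\]

\begin{proposition}\label{KERNEL}
We have $e^{-\alpha^2}\Phi=\cO(Me^{-c\alpha^2})$. For $\ta\le1/8$ and $b\ge\beta/2$ there is a linear functional $\Psi(\ta)$ on $X^2$ such that
\begin{gather}
K=\vartheta(r)\chi_+(\alpha)\chi_-(\ta)\,e^{\ta^2-\alpha^2}\Phi(\alpha)\Psi(\ta)D+\cO(e^{-c\beta}M\Gamma),\label{RANK}\\
\Psi(\ta)D=\Psi_0(\ta)D+\cO(\ta^{3/2}),\qquad\Psi_0(\alpha)Z:=\int(\xi+i\kappa F_1)\,\omega\,d\xi.\label{PSI}
\end{gather}
\end{proposition}
\begin{proof}
\emph{Upper bound.} On $[0,\delta]$ and $[\alpha_0-\delta,\alpha_0+\delta]$, the size of $\omega$ grows by at most $Ce^{C\delta\beta}$. In between we use \eqref{MODES}. For $\alpha\ge\alpha_0+\delta$, coercivity and \eqref{HDOT} bound the growth by $C_\delta(1+\alpha)^{C_\delta}$. Since multiplication by $iP$ is skew, successive energy estimates for $\omega$, $s$, and $s'$ give
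\[
\|Z(\alpha)\|_{X^2}\le C(1+\beta\alpha)^2\Big(\|Z(\ta)\|_{X^2}+\sup_{[\ta,\alpha]}\|\omega\|_A\Big).
\]
For $\alpha\ge C\beta$ we use instead $e^{C\beta(\alpha-\ta)}\le e^{(\alpha^2-\ta^2)/4}$. Altogether,
\[
\|\cU(\alpha,\ta)\|\le L\,e^{b(G(\alpha)-G(\ta))}e^{(\alpha^2-\ta^2)/4}.
\]
Duhamel's formula and $\|e^{\sigma\cL}\partial_\xi\|\le C(1+\sigma^{-1/2})$ then give
\begin{equation}\label{UPPER}
\|K\|\le L\,e^{b(G(\alpha)-G(\ta))}\,\Gamma .
\end{equation}

\emph{Rank one.} Define
$\Psi(\ta)Z=p_+(\cU(\frac14,\ta)Z)/p_+(\Phi(\frac14))$.
By \eqref{LOWER}, $\|\Psi(\ta)\|\le Le^{-bG(\ta)}$. The solution $\cU(\alpha,\ta)Z-\Phi(\alpha)\Psi(\ta)Z$ therefore has size at most $L\|Z\|$ at $\ta$. It has $p_+=0$ at $\alpha=1/4$, so its first component is either zero or outside the unstable cone on $[\max(\ta,\delta),1/4]$. Hence its size at $1/4$ is still at most $L\|Z\|$, and it has missed the factor $e^{bG(1/4)}$. Wherever one of the three cutoffs differs from one, \eqref{UPPER} already gains $e^{-c\beta}$. This proves \eqref{RANK} without derivatives.

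\emph{Small $\ta$.} Integration by parts gives $\int\xi\cL\omega=0$ and
$\int\xi T_0\omega=2\int F'\omega=\int F_1(\cL+\frac12)\omega$.
So, if $\omega^\perp$ is the component orthogonal to $P'$ in $X$, every solution obeys
\[
\big|\tfrac d{d\tau}\Psi_0Z\big|\le C\beta^2\alpha^2\|\omega\|_X,\qquad
\tfrac d{d\tau}\|\omega^\perp\|_X\le-\|\omega^\perp\|_X+C\beta\alpha\|\omega\|_X .
\]
For $\alpha\le c/\beta$ we have $|\Psi_0Z|+\|\omega^\perp\|_X\approx\|\omega\|_X$ and $\Psi_0\Phi=1+O(\beta^2\alpha^2)$. On that range, a continuity argument shows that a solution with $\Psi_0Z=0$ at $\ta$ satisfies $\|\omega(\alpha)\|_X\le C(\ta/\alpha)^{7/4}\|\omega(\ta)\|_X$. Apply this to $Z-\Phi\,\Psi_0Z/\Psi_0\Phi$. Since $\Psi Z$ depends only on $\omega$, is constant along solutions, and $\Psi\Phi=1$, we get $\|\Psi-\Psi_0\|\le L\ta^{7/4}$. Running the equation first for one unit of $\tau$ gives the same bound for $(\Psi-\Psi_0)D$. For $\ta\gtrsim1/\beta$ the bound is trivial.

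\emph{Derivatives.} The kernel $K$, the solution $e^{-\alpha^2}\Phi$, and the numerator and denominator of $\Psi D$ are holomorphic in a complex conic neighborhood of the real $k\ne0$. This follows from the Duhamel series, because \eqref{BS} persists there and $e^{\sigma\cL}$ is a holomorphic contraction for $\re\sigma>0$. The same series bounds them by $e^{C\beta^2}$ times their real upper bounds, with a smaller $c$ in the Gaussian factors. The two-constants theorem, on a polydisc of radius $|k|/\beta$, shows that the real upper bounds persist within distance $|k|\beta^{-3}$ of the real points. By Cauchy's estimates and \eqref{LOWER}, we obtain the claim for $\Phi$, as well as $K=\cO(M\Gamma)$ and $\Psi D=\cO(1)$. Interpolating these bounds with the bounds on the remainders gives \eqref{RANK} and \eqref{PSI}.
\end{proof}

\section{The Amplitude Equation}
\subsection{The Sign of the Reynolds Stress}
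Write $\av h=\int_0^\infty\!\int_\R h\,d\xi\,d\alpha$, and note that $\av{\dot h}=-\frac12\av h$.

\begin{lemma}\label{SIGN}
Let $v$ be the velocity of $M^{-1}\chi_+(\alpha)e^{-\alpha^2}\Phi$, and let $R_{ij}=\re(v_i\bar v_j)$. If $|\theta|\le c$ and $\beta$ is large, then
\[
\av{\beta F'R_{12}-R_{11}+R_{22}}\ge c\av{|v|^2}-e^{-c\beta}.
\]
\end{lemma}
\begin{proof}
Let $I=F'/\xi=\int_0^1P(\sigma\xi)d\sigma$ and $\phi=2I-P$. We claim that $|I'|\le I/3$ and $|\phi'|\le\phi/3$. For $\xi>0$,
\[
I'=-(I-P)/\xi,\qquad\phi'=-(\phi-P)/\xi+\xi P/2 .
\]
From $I\ge(1+\xi^2/6)P$ we get $I'\le0$ and $\phi'\le\xi P/6\le\phi/3$. The lower bounds are clear for $\xi\ge3$. For $\xi\le3$ they follow from $I\le1$, $\phi\le1+\xi^2/4$, and $1-\xi/3\le P$. The last inequality holds because the only interior maximum of $(1-\xi/3)/P$ is $e/3$, at $\xi=2$. Consequently
\[
m:=\frac{(F+P)(\xi)-(F+P)(\sqrt2)}{\varrho}=\int_0^1\phi\big(\sqrt{\sigma\xi^2+2-2\sigma}\big)\,d\sigma
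\]
satisfies $|m'|\le m/3$ and $m\ge AP$.

The region where $\chi_+\ne1$ contributes $O(e^{-c\beta})$ to all integrals below, so we may compute with the exact solution $M^{-1}e^{-\alpha^2}\Phi$ of \eqref{OS}. Test the two equations with $m\bar\omega/P$ and $2I\bar s/P$. Using \eqref{WEIGHT} and $\re(\omega\bar v_2)=\re(\psi'\bar v_2)'$, we obtain
\begin{align*}
\av{b(F'+P')\re(\psi'\bar v_2)}&\ge\av{(\alpha^2-\tfrac14-\tfrac1{36})\,m|\omega|^2/P},\\
\av{-\beta\sin\theta\,F'\re(s\bar v_2)}&\ge\av{(\alpha^2-\tfrac14-\tfrac1{36})\,2I|s|^2/P}.
\end{align*}
The energy identity for the first equation gives
\[
\av{-bP'\re(\psi'\bar v_2)-|\psi'|^2+|v_2|^2}=\av{|\omega|^2-\tfrac32(|\psi'|^2+\alpha^2|\psi|^2)+2\alpha^2|\psi|^2}.
\]
As a form in $\psi$, the right side has Fourier symbol $(\eta^2+\alpha^2-\frac34)^2+2\alpha^2-\frac9{16}$, which is nonnegative for $\alpha^2\ge9/32$. Also $\frac9{32}>\frac14+\frac1{36}$. Add the three relations and use $v_1=\psi'\cos\theta-s\sin\theta$. This proves the claim with $|\psi'|^2$ in place of $R_{11}$, and the difference is $O(|\theta||v|^2)$.
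\end{proof}

\subsection{Reduction to a Scalar Equation}
Let $\Delta_N$, $N\in2^{\mathbb Z}$, be the Littlewood-Paley projections onto $N/2\le|k|\le2N$. Let $0<\gamma<1$; all estimates are uniform in $\gamma$. For functions $\sigma(x)$ and $a(x,z)$ put
\[
|\sigma|_N=\|\sigma\|_{L^\infty}+N^\gamma\|\sigma\|_{L^2},\qquad
\|a\|_N=N\int|\Delta_Na(\cdot,z)|_N\,dz,\qquad\|a\|=\sup_N\|a\|_N .
\]
A \emph{seed} is a real distribution $a$, taken modulo polynomials, that is even in $z$, has spectrum in $|r|\le2\epsilon$, and has $\|a\|<\infty$. A source $\sigma$ on the $x$-axis generates the seed
\[
\widehat{S\sigma}(k)=ik_x\vartheta(r/2)\hat\sigma(k_x),\qquad\|S\sigma\|_N\le C_jN^{2-j}|\sigma^{(j)}|_N .
\]
Rescaling $z$ shows that $C_j$ does not depend on $\epsilon$. We say that $Q$ has symbol $q$ if $\widehat{Q(a,\tilde a)}(k)=(2\pi)^{-2}\int q(k,k')\hat a(k')\hat{\tilde a}(k-k')dk'$. For such symbols, $\cO$ also includes derivatives in $k'$ at scale $|k'|$.

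\begin{proposition}\label{RED}
For small $\epsilon$ and large $\beta$ there are a symmetric bilinear map $Q$ and a map $\mathcal R$ on seeds, and a linear map $\cT$ from seeds to functions of $x$, with the following properties.
\begin{enumerate}
\item The symbol of $Q$ is $\cO(|k|/|k'|)$ and is supported in $|k|\le2^{-9}|k'|$. Consequently
\begin{equation}\label{CRUDE}
\|Q(a,\tilde a)\|_N\le L\sum_{N\le N'\sim N''}(N/N')^2\|a\|_{N'}\|\tilde a\|_{N''}.
\end{equation}
\item The map $\cT$ commutes with translations in $x$, $\cT S\sigma=\sigma'$, and $N|\cT\Delta_Na|_N\le C\|a\|_N$. If $\sigma$ has spectrum in $\Omega/2\le|k_x|\le4\Omega$ and $N\le\Omega/16$, then
\begin{equation}\label{KEY}
\|Q(a,S\sigma)-S(\sigma'\cT a)\|_N\le\Big(C\epsilon^2+L\sqrt{N/\Omega}\Big)N^2\|\sigma\|_{L^\infty}\max_{\frac\Omega{16}\le N'\le16\Omega}\|a\|_{N'} .
\end{equation}
The term $C\epsilon^2$ may be omitted when $a$ is in the range of $S$.
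\item On the ball $\|a\|\le e^{c\beta}$ we have $\|\mathcal R(a)\|\le e^{-c\beta}$. On this ball $Q$, $\mathcal R$, and $\cT$ are continuous for locally uniform convergence of each dyadic block. Every nonzero solution in this ball of
\begin{equation}\label{AMP}
a=Q(a,a)+\mathcal R(a)
\end{equation}
yields a field $w$ as in Theorem \ref{MAIN}.
\end{enumerate}
Parts (1) and (2) also hold for complex seeds, and with the $L^2$ part of all norms omitted.
\end{proposition}
\begin{proof}
\emph{Step 1.} Regard $Z$ as the rescaled horizontal vorticity, a function of $(t,x,z)$ with values in $L^2(P^{-1}d\xi)$. Define
\[
\|Z\|_{\cZ_j}=\sup_{t,N}\ t^{-1/2}(1+N\sqrt t)^j\int\big(\|\Delta_NZ\|_{L^\infty_x}+t^{-\gamma/2}\|\Delta_NZ\|_{L^2_x}\big)dz .
\]
On a dyadic block, a multiplier of class $\cO(B)$ has a kernel with $L^1$ norm at most $LB$. By \eqref{BS}, the blocks of the rescaled velocity obey the bounds of $Z$, with values in $L^2_\xi\cap L^\infty_\xi$. The vertical vorticity $\pm i\alpha s$ loses one factor $N\sqrt t$. Bernstein's inequality in $z$ and summation over $N$ show that the left side of \eqref{BOUND} is at most $C\|Z\|_{\cZ_3}$.

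Let $\cN$ be the rescaled, symmetrized form of $w\times\curl w$. In a product of two blocks, estimate the one of lower frequency $N_1$ in $L^\infty_z$. This gains the factor $N_1\sqrt t$ at low frequency, and shows that $\cN:\cZ_3\times\cZ_3\to\cZ_2$ is bounded.

Let $\varkappa(r)=(1+\rho r^2)(1+r^2)^{-1/2}$, with $|\rho|\le C$ to be chosen. Define
\[
\widehat{\cW a}=M^{-1}\varkappa\vartheta(r)\chi_+e^{-\alpha^2}\Phi\,\hat a,\qquad
\widehat{\cV g}=\varkappa^{-1}\vartheta(r/2)\int\chi_-e^{\alpha^2}\Psi D\hat g\,d\tau .
\]
By Proposition \ref{KERNEL}, $\cW$ maps seeds to $\cZ_3$ and $\cV$ maps $\cZ_2$ to seeds, both with norm at most $L$. Moreover,
$\int_{-\infty}^\tau\Gamma\,\tilde t^{1/2}(1+\ta)^{-2}d\tilde\tau\le Ct^{1/2}(1+\alpha)^{-3}$.
So by \eqref{RANK}, Equation \eqref{PERT} with zero data follows from
\[
Z=M(\cW\cV+\mathcal K_0)\cN(Z,Z),\qquad\|\mathcal K_0\|_{\cZ_2\to\cZ_3}\le e^{-c\beta}.
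\]

Let $\mu$ be a real number with $1/L\le|\mu|\le L$, to be chosen, and put $Y=M\mu Z$. The equation is implied by the system
\[
Y=\cW a+\mu^{-1}\mathcal K_0\cN(Y,Y),\qquad a=\mu^{-1}\cV\cN(Y,Y).
\]
For $\|a\|\le e^{c\beta}$, with $c$ small, the contraction principle solves the first equation with $Y=\cW a+O(e^{-3c\beta})$. The second equation is then \eqref{AMP}, with
$Q(a,\tilde a)=\mu^{-1}\cV\cN(\cW a,\cW\tilde a)$ and $\|\mathcal R(a)\|\le e^{-c\beta}$.
Continuity follows by dominated convergence, because the kernels are integrable and the dyadic sums and Picard iterates converge uniformly.

A solution $a\ne0$ gives $Y\ne0$, hence a nonzero solution $w$ of \eqref{PERT} satisfying \eqref{BOUND}. For $t>0$ it is bounded and in $H^1$, so it is smooth by parabolic regularity. The energy equality and the Duhamel formula hold from any positive time, and \eqref{BOUND} lets that time tend to zero.

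\emph{Step 2.} We compute the symbol. Its support is determined by $\chi_\pm$. Up to a gradient, $g=\cN$ is minus the divergence of the symmetrized product $R$ of the two velocities. Therefore
\begin{gather*}
g_\parallel'-i\alpha g_2=-i\alpha(R_{\parallel\parallel}-R_{22})'-R_{\parallel2}''-\alpha^2R_{\parallel2},\\
\Psi_0Dg=i\alpha\int(R_{\parallel\parallel}-R_{22}-bF'R_{\parallel2})\,d\xi+O\Big(\beta\alpha^2\int(1+\xi^2)|R|\,d\xi\Big).
\end{gather*}
On the support of $\chi_+$ the velocities decay exponentially in $\xi$, so the last integral is controlled. In the main term, we may replace the wave at frequency $k-k'$ by the conjugate of the wave at $k'$, and $\chi_-e^{\alpha^2}$ by one. The error in the symbol is $\cO(|k|^2/|k'|^2)$. By \eqref{PSI}, the symbol of $\mu Q$ is thus
\begin{equation}\label{SYMBOL}
\frac{ik_x}{|k_x'|}\vartheta(r/2)\frac{q_1(r')+rq_2(r')+r^2q_3(r')}{1+\rho r^2}+\cO\big((|k|/|k'|)^{3/2}\big).
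\end{equation}
Here $r'=k_z'/k_x'$ and, with $R_{ij}$ as in Lemma \ref{SIGN},
\[
(q_1,q_2,q_3)=\frac{2\vartheta^2\varkappa^2}{\sqrt{1+r'^2}}\av{(R_{11}-R_{22}-\beta F'R_{12},\ 2R_{13}-\beta F'R_{32},\ R_{33}-R_{22})}.
\]
Reflection in $z$ shows that $q_2$ is odd.

Since $|p_+|\le C_\delta\|v\|_{L^2}$, estimate \eqref{LOWER} for $|r'|\le1/\beta$ gives $\int\vartheta^2\av{|v|^2}dr'\ge1/L$. Lemma \ref{SIGN} then yields
\[
1/L\le-\int q_1\le L,\qquad\|q_1\|_{L^1}+\|q_3\|_{L^1}\le C\Big|\int q_1\Big|,
\]
uniformly for $|\rho|\epsilon^2\le1/8$. By the intermediate value theorem we can choose $|\rho|\le C$ so that $\int(q_3-\rho q_1)=0$. Set
\[
\mu=\frac1{2\pi}\int q_1,\qquad\cT a(x)=\frac1{2\pi\mu}\iint q_1(r')\,a(x-r'z,z)\,dz\,dr',
\]
and define $\tilde\cT$ in the same way with $q_3-\rho q_1$ in place of $q_1$. Both satisfy the bound in (2). Also $\cT S\sigma=\sigma'$ and $\tilde\cT S\sigma=0$.

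Expanding a symbol in a Fourier series on $|k|\sim N$, $|k'|\sim N'$ reduces it to products of translates. Bernstein's inequality in $z$ then contributes a factor $N/N'$ in our norms, which proves \eqref{CRUDE}. In $Q(a,S\sigma)$ we may replace $S\sigma$ by $\sigma'(x)\delta_0(z)$, since $\vartheta(r/2)=1$ on $\supp\vartheta$. The contribution of $q_2$ vanishes because $a$ is even in $z$. The main term of \eqref{SYMBOL} gives exactly
\[
S(\sigma'\cT a)+\frac{r^2}{1+\rho r^2}\,S(\sigma'\tilde\cT a),
\]
and the multiplier in front of the second term has norm $O(\epsilon^2)$. The remainder in \eqref{SYMBOL} is estimated as in \eqref{CRUDE}. This proves \eqref{KEY}.
\end{proof}

\section{Construction of the Cascade}\label{sec:cascade}
By \eqref{KEY}, Equation \eqref{AMP} says roughly that $a=S\sigma$, where $\sigma$ is the low frequency part of $(\sigma')^2$. Our solution has infinitely many \emph{cycles}, listed in order of increasing frequency. A cycle has generations $0,\dots,J$, and generation $n+1$ creates generation $n$. Generation $0$ vanishes to fourth order on a lattice, which lets us cut holes in the support of all higher generations. Generations $J,\dots,2$ progressively reduce the relative error, so that generation $1$ does not excite intermediate frequencies.

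\subsection{Parameters}
Choose $\lambda=e^{o(\beta)}$, tending to infinity, so large that the factors $L$ in Proposition \ref{RED} are $\lambda^{o(1)}$. From now on $L$ denotes any factor $\lambda^{o(1)}$. Put
\[
\Lambda=\lambda^{1000},\qquad\lambda_n=\Lambda\,\epsilon^{(n-1)/20},\qquad\eta_n=\lambda_n^{-10}=\sqrt\epsilon\,\eta_{n+1},
\]
and let $J$ be the last index with $\lambda_J\ge\lambda$. We take $\epsilon$ so small that $3^J\le\lambda^{1/10}$. The frequencies of a cycle satisfy
\[
k_1=\Lambda k_0,\qquad k_{n+1}=\lambda_nk_n\quad(1\le n<J),\qquad k_{J+1}=\lambda^{40}k_J,
\]
where $k_{J+1}$ is the $k_0$ of the next cycle. We write $k_-$ for the $k_J$ of the previous cycle. Cycle number $i\in\mathbb Z$ has $k_0=\Lambda_*^i$, where $\Lambda_*=k_{J+1}/k_0$. Only the cycles with $i\ge1$ will carry waves. Define amplitudes by
\[
k_0^2B_0^2=\lambda^4k_-^{-2},\qquad k_1^2B_1^2=B_0,\qquad2\epsilon k_{n+1}^2B_{n+1}^2=B_n\quad(1\le n<J),
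\]
and let $D_n=k_n^2B_n$. Then $D_0=\lambda^{42}$ and $B_1\le B_0/\Lambda$. By induction, $\lambda_n\le D_n\le\lambda_n^3$ and $B_{n+1}\le B_n/\lambda_n$ for $n\ge1$.

\emph{Zone} $n$ of a cycle is the range $k_n/16\le N<k_{n+1}/16$. We shall tolerate an error of size
\[
\delta(N)=\begin{cases}\lambda^{-60}&\text{in zone }0,\\ \eta_nD_n(N/k_n)^3&\text{in zone }n,\ 1\le n<J,\\ \eta_JD_J&\text{in zone }J.\end{cases}
\]
Thus $\lambda^{-C}\le\delta\le\lambda^{-4}$, and $\delta\ge\lambda^{-10}$ in zone $J$. Let $\delta_n(N)$ equal $\delta(N)$ in zone $n$, equal $\delta(k_n)(N/k_n)^2$ below it, and vanish above it. The numbers $\delta(k_n)/k_n^2$ decrease geometrically, and each is at most $C\delta(N)/N^2$ on the preceding zone. Summing over all zones of all cycles,
\begin{equation}\label{SUM}
\sum\delta_n(N)\le C\delta(N).
\end{equation}

An error in generation $n$ is \emph{negligible} if its norm $\|\cdot\|_N$ is $O(\lambda^{-j}\min(N/k_n,k_n/N))$ for every $j$. All our seeds have size at most $\lambda^C$, so by \eqref{CRUDE} such errors can be ignored. Statements about spectra are understood up to negligible errors. For example, an envelope whose $j$th derivatives are $O((L\Omega)^j)$ has spectrum in $|k_x|\le\lambda\Omega$.

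\subsection{One Cycle}
Let $\ell=\lambda^{-60}/k_0$. Each cycle receives from the previous one a finite union $E$ of intervals of length at least $\lambda^{100}/k_-$. Let $\zeta_0$ be a cutoff at scale $\ell$ that vanishes within $2\ell$ of $(2\pi/k_0)\mathbb Z$ and equals one beyond distance $3\ell$. The set passed to the next cycle is the closed $\ell$-neighborhood $E'$ of $E\cap\supp\zeta_0$. Since a gap of length $2\ell$ is removed from each period,
\[
|E'|\le(1-\lambda^{-60}/4)|E|=:\Lambda_*^{-2\gamma}|E| .
\]
This defines $\gamma$. Choose cutoffs $\zeta_1,\tilde\zeta_2,\zeta_2,\dots,\tilde\zeta_J,\zeta_J$ at scale $\ell/J$, supported in $E'$. Each is to equal one on $E\cap\supp\zeta_0$ and near the supports of its predecessors in this list. To start, cycle $0$ passes on an interval of length $2\ell$ and a cutoff $\zeta_J$ at scale $\ell$, supported there and equal to one somewhere. Then a function $\sigma$ supported in $E$ or $E'$ satisfies $|\sigma|_N\le C\|\sigma\|_{L^\infty}$ for $N\le k_{J+1}$. This is the only use of the holes.

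A cycle also receives the previous cutoff $\zeta_J$, now called $\zeta$, and a real \emph{target} $\varphi$. These satisfy $\zeta=1$ on $\supp\varphi$ and $|\varphi^{(j)}|\le C_j\lambda_J^3k_-^{j-2}$. For cycle $1$ we take $\varphi=0$. Let $\chi$ be the positive multiple of $\sin^4(x/2)$ for which $(\chi')^2$ has mean one, and let $\bar\chi$ be its mean. Define
\begin{gather*}
d=\zeta\Big(1+\frac{\varphi}{k_0^2B_0^2}\Big)^{1/4},\qquad\sigma_0=B_0d^2\chi(k_0x),\qquad a_0=S(\sigma_0-\bar\chi B_0d^2),\\
c_0=\zeta_0\,d\sqrt{\chi(k_0x)/2},\qquad\sigma_1=B_1c_0e^{ik_1x},\qquad
\sigma_{n+1}=B_{n+1}e^{ik_{n+1}x}\Big(\zeta_n+\frac{\epsilon\sigma_n}{B_n}\Big).
\end{gather*}
These are smooth, and
\begin{equation}\label{DESIGN}
k_0^2B_0^2d^4=k_0^2B_0^2\zeta^4+\varphi,\qquad2k_1^2|\sigma_1|^2=\zeta_0^2\sigma_0 .
\end{equation}
Each carrier in $\sigma_n$ has sidebands on one side only, so the set of frequencies is closed under the interactions. This allows us to correct the $\sigma_n$ to an exact chain.

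\begin{lemma}\label{TOWER}
There are seeds $a_1,\dots,a_J,a_\flat$, depending continuously on $c_0$, with
\[
\sum_{n=2}^JQ(a_n,a_n)=\sum_{n=1}^{J-1}a_n+a_\flat
\]
and the following properties.
\begin{enumerate}
\item $a_n$ has spectrum in $||k_x|-k_n|\le k_n/10$, and $\|a_n-2\re S\sigma_n\|\le\lambda^{-1/4}D_n$.
\item $a_1$ has spectrum in $||k_x|-k_1|\le\lambda^{62}k_0$, and $\|a_1-2\re S\sigma_1\|\le\Lambda^{-1/3}D_1$.
\item $a_\flat$ has spectrum in $|k_x|\le\lambda^{62}k_0$, and $\|a_\flat\|_N\le LB_1N^2$.
\item $a_J=S\sigma_*$ up to a negligible error. Here $\sigma_*$ is $2\re\sigma_J$ with $c_0$ replaced by $c_0/\mathfrak m$, for a constant $\mathfrak m=1+O(\lambda^{-1/3})$ independent of $c_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $c_l=\zeta_l$ for $l\ge1$, $\nu_{nl}=k_{l+1}+\dots+k_n$, and $D_{nl}=D_n\epsilon^{n-1-l}$. Then
\[
\sigma_n=B_n\sum_{l<n}\epsilon^{n-1-l}c_le^{i\nu_{nl}x},
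\]
and for $l<m<n$ we have $c_l\bar c_m=c_l$ and $\nu_{nl}-\nu_{nm}=\nu_{ml}$. Truncate the $c_l$ to frequencies $|k_x|\le\lambda^{61}k_0$, which is a negligible change. Define by downward recursion
\[
a_{Jl}=B_J\epsilon^{J-1-l}S(c_le^{i\nu_{Jl}x}),\qquad a_{ml}=2\sum_{n>m}Q(a_{nl},\bar a_{nm})\quad(l<m<J).
\]
Set $a_n=2\re\sum_la_{nl}$ and $a_\flat=2\sum_{n\ge2}\sum_lQ(a_{nl},\bar a_{nl})$. The stated identity holds because $Q$ vanishes on two positive frequencies. Bandwidths at most double at each step, which gives the claims about spectra.

First suppose that all $c_l$ equal one, omit the $L^2$ norms, and call the result $h_{nl}$. It is $e^{i\nu_{nl}x}$ times a function of $z$. Write
\[
h_{nl}=\mathfrak m_{nl}s_{nl}+h^\perp_{nl},\qquad s_{nl}=B_n\epsilon^{n-1-l}Se^{i\nu_{nl}x},\qquad\cT h_{nl}^\perp=0,
\]
and let $x_n=\max_l|\mathfrak m_{nl}-1|$ and $y_n=\max_l\|h^\perp_{nl}\|/D_{nl}$. By \eqref{KEY},
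\[
2Q(s_{n+1,l},\bar s_{n+1,n})=s_{nl}+O(L\lambda_n^{-1/2}D_{nl}).
\]
The terms linear in $h^\perp$ are at most $(C\epsilon^2+L\lambda_n^{-1/2})y_{n+1}D_{nl}$, again by \eqref{KEY}. By \eqref{CRUDE}, the quadratic terms are at most $Ly_{n+1}^2D_{nl}$, and the generations above $n+1$ contribute at most $L\lambda_n^{-1}D_{nl}$. As long as the earlier $x_j,y_j$ are at most $\lambda^{-1/3}$, we get
\[
y_n\le C\epsilon^2y_{n+1}+L\lambda_n^{-1/2},\qquad x_n\le3x_{n+1}+y_{n+1}+L\lambda_n^{-1/2}.
\]
Starting from $x_J=y_J=0$, and using $\lambda_{n+1}=\epsilon^{1/20}\lambda_n$, we find $y_n\le L\lambda_n^{-1/2}$ and $x_n\le3^JL\lambda^{-1/2}\le\lambda^{-1/3}$.

Now restore the envelopes. They shift frequencies by at most $2\lambda^{61}k_0$. By the derivative bounds on the symbol, pulling them out of $Q$ at output frequency $k_n$ costs a relative error $L\lambda^{61}k_0/k_n$. So $z_n=\max_l\|a_{nl}-c_lh_{nl}\|/D_{nl}$ satisfies
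\[
z_n\le Lz_{n+1}+L\lambda^{61}k_0/k_n,\qquad z_{J+1}:=0 .
\]
Since $k_{n+1}/k_n\ge\lambda\gg L$, this gives $z_n\le2L\lambda^{61}k_0/k_n\le\Lambda^{-1/2}$. Pulling the envelopes out of $S$ has the same cost. Finally, run the construction with $c_0/\mathfrak m_{10}$ in place of $c_0$. This gives (1), (2), and (4), and (3) follows from \eqref{CRUDE}.
\end{proof}

\subsection{The Fixed Point}
\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $\mathcal B$ be the set of seeds $f$ with $\|f\|_N\le\delta(N)$ for all $N$. It is convex. By the Arzel\`a-Ascoli theorem and Fatou's lemma, it is compact for locally uniform convergence of each block.

Given $f\in\mathcal B$, we define corrections that cancel $\cT f$ near each carrier. Let $\Pi_n$ be a smooth multiplier supported in $k_n/2\le k_x\le2k_n$ and equal to one on $[3k_n/4,3k_n/2]$. In each cycle $i\ge1$ set
\[
v_n=\partial_x^{-1}\Pi_n\cT f,\qquad u_1=0,\qquad u_{n+1}=\epsilon\frac{B_{n+1}}{B_n}e^{ik_{n+1}x}u_n-\tilde\zeta_{n+1}v_{n+1},
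\]
and $b_n=2\re Su_n$. By induction, $|u_n^{(j)}|\le C_j\eta_nB_nk_n^j$, the spectrum of $u_n$ lies in $[k_n/4,4k_n]$, and $\zeta_n=1$ on $\supp u_n$. We pass to the next cycle the target $\varphi=\sigma_*+2\re u_J$. It has the required support and bounds, and $S\varphi=a_J+b_J$.

Summing over the cycles $i\ge1$, put
\[
\tilde f=f+\sum b_n,\qquad a=\tilde f+\sum a_n,\qquad\mathcal F(f)=f+Q(a,a)+\mathcal R(a)-a .
\]
Then $\|a\|\le\lambda^C$. The map $\mathcal F$ is continuous, because each block of $a$ depends on finitely many cycles up to uniformly small tails. We show that $\mathcal F(\mathcal B)\subset\mathcal B$. Distinct generations do not interact in $Q$. So by Lemma \ref{TOWER}, $\mathcal F(f)$ is the sum of $Q(\tilde f,\tilde f)+\mathcal R(a)$ and, over all cycles, of the terms
\begin{align*}
\mathrm I_n&=2Q(a_{n+1},\tilde f)-b_n\qquad(1\le n<J),\\
\mathrm{II}&=Q(a_1,a_1)+a_\flat+2Q(a_1,\tilde f)-S\sigma_0,\\
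\mathrm{III}&=Q(a_0,a_0)+2Q(a_0,\tilde f)+\bar\chi B_0S(d^2)-S\varphi .
\end{align*}

\emph{The quadratic error.} We have $\|\tilde f\|_N\le C\delta(N)$. If $N'$ is in zone $n$ and $N\le N'$, then $(N/N')^2\delta(N')^2\le C\lambda^{-3}\delta_n(N)$; for $1\le n<J$ this uses $\eta_nD_n\lambda_n^4\le\lambda^{-3}$. A zone contains $O(\log\lambda)$ blocks. By \eqref{CRUDE}, \eqref{SUM}, and $\lambda=e^{o(\beta)}$,
\[
\|Q(\tilde f,\tilde f)+\mathcal R(a)\|_N\le L\lambda^{-3}\delta(N).
\]

\emph{The term $\mathrm I_n$.} It vanishes above zone $n$. Elsewhere we replace $a_{n+1}$ by $2\re S\sigma_{n+1}$ and apply \eqref{KEY}. Since $B_{n+1}\eta_{n+1}D_{n+1}=\frac12\epsilon^{-3/2}\eta_nB_n$, the term $2Q(a_{n+1},\tilde f)$ equals
\[
S\big(4\re(\bar\sigma_{n+1}'(u_{n+1}+v_{n+1})')\big)
\]
up to an error $\big(C\sqrt\epsilon+L\lambda^{-1/4}+L\sqrt{N/k_{n+1}}\big)\eta_nB_nN^2$. Near $\supp\sigma_{n+1}$ we have $u_{n+1}+v_{n+1}=\epsilon B_{n+1}B_n^{-1}e^{ik_{n+1}x}u_n$. Hence the source in the last display is
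\[
2\re\big((\zeta_n+\epsilon\bar\sigma_n/B_n)u_n\big)+O(\eta_nB_n/\lambda)=2\re u_n+O(\epsilon\eta_nB_n).
\]
It follows that $\|\mathrm I_n\|_N\le C\sqrt\epsilon\,\delta_n(N)$.

\emph{The term $\mathrm{II}$.} By \eqref{CRUDE}, $\|Q(a_1,\tilde f)\|_N\le L\Lambda^{-4}(N/k_1)^2$, and this term vanishes above zone $0$. The other terms live on $N\le C\lambda^{62}k_0$. There Lemma \ref{TOWER}, \eqref{KEY}, and \eqref{DESIGN} give
\[
\|Q(a_1,a_1)+a_\flat-S(\zeta_0^2\sigma_0)\|_N\le L\Lambda^{-1/3}B_0N^2\le\lambda^{-100}\min(1,N/k_0)^2 .
\]
Because $\chi$ vanishes to fourth order, $(1-\zeta_0^2)\sigma_0$ is $O(\lambda^{-240}B_0)$ and its second derivative is $O(\lambda^{-120}D_0)=O(\lambda^{-78})$. Hence $\|\mathrm{II}\|_N\le\lambda^{-1}\delta_0(N)$.

\emph{The term $\mathrm{III}$.} By \eqref{CRUDE}, $\|Q(a_0,\tilde f)\|_N\le L\lambda^{-18}(N/k_0)^2$, and this term vanishes for $N\ge k_0/16$. The other terms live on $N\le C\lambda k_-$. There \eqref{KEY} gives
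\[
\|Q(a_0,a_0)-S(k_0^2B_0^2d^4)\|_N+\|B_0S(d^2)\|_N\le\lambda^{-15}(N/k_-)^2 .
\]
All these errors are at most $\lambda^{-1}\delta_J(N)$, where $\delta_J$ belongs to the previous cycle. By \eqref{DESIGN}, only $\lambda^4k_-^{-2}S(\zeta^4)$ remains. In the notation of the previous cycle, it lives on $N\le\lambda^{62}k_0$ and has size $C\lambda^4(N/k_J)^2\le\lambda^{-1}\delta_0(N)$.

By \eqref{SUM}, $\|\mathcal F(f)\|_N\le C\sqrt\epsilon\,\delta(N)$ for large $\beta$, with $C$ independent of $\epsilon$. Fix $\epsilon$ with $C\sqrt\epsilon\le1$. The Schauder-Tychonoff theorem gives a fixed point of $\mathcal F$, and the corresponding $a$ solves Equation \eqref{AMP}. It is nonzero, because near $k_0$ the seed $a_0$ has size comparable to $\lambda^{42}$, while everything else is $O(\lambda^{-60})$. Proposition \ref{RED} now gives $w$. Its translates are distinct because $w(t)\in L^2$.
\end{proof}

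\section{Uniqueness Statements}
\begin{proof}[Proof of Proposition \ref{UNIQ}]
For (1), the mild formulation gives
\[
\|w(t)\|_{L^2}\le Cc_0\int_0^t(t-\tilde t)^{-1/2}\,\tilde t^{-1/2}\|w(\tilde t)\|_{L^2}\,d\tilde t\le C\pi c_0\sup_{(0,T)}\|w\|_{L^2},
\]
so $w=0$ if $c_0$ is small.

For (2), no symmetry is assumed. For almost every $k$, the norm $\|\hat w(t,k)\|_{L^2_y}$ tends to zero along a sequence $t_j\to0$. Let $\mathcal E$ be the energy of the components along $e_\parallel$ and $e_2$. Incompressibility gives $\|\hat w_2\|_{L^\infty_y}^2\le C|k|\mathcal E$, so
\[
\partial_t\mathcal E\le C|k|^{1/2}\|\partial_yU\|_{L^2_y}\,\mathcal E\le C\beta|k|^{1/2}t^{-3/4}\mathcal E .
\]
The coefficient is integrable at $t=0$, so $\mathcal E=0$. The remaining component then solves an unforced advection-diffusion equation and also vanishes. Finally, an eigenfunction with eigenvalue $\nu$ would give a solution whose $L^2$ norm is proportional to $t^{\re\nu+1/4}$.
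\end{proof}

\end{document}
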